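\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ev}{\mathbf E}
\newcommand{\pr}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Var}{Var}

\title{The likelihood ratio test for exponential mixtures:\\
degrees of freedom as zeros of a Gaussian power series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the null distribution of the likelihood ratio test of one exponential distribution against an arbitrary mixture of exponentials. With no restriction on the mixing measure, the statistic is asymptotically normal with mean $(\log n)/(2\pi)$ and variance $2(\pi-1)\pi^{-2}\log n$. When the rates are confined to a suitable compact interval, it converges to a chi-squared law with a random number of degrees of freedom. This number is distributed as the number of zeros of the real i.i.d.\ Gaussian power series in an interval, plus a fair coin. In that case we also compute the mean of the limit law of the number of fitted components. The proofs rest on the observation of Peres and Vir\'ag that conditioning the series to vanish at given points multiplies it by a Blaschke product.
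\end{abstract}

\section{Introduction}

Let $p_\lambda(y)=\lambda e^{-\lambda y}$ for $y>0$, and let $p_\mu=\int p_\lambda\,d\mu(\lambda)$ for a probability measure $\mu$ on $(0,\infty)$. These mixtures are the completely monotone densities. Given a sample $Y_1,\dots,Y_n$ and an interval $\Theta$ of rates, the {\bf likelihood ratio statistic} for homogeneity is
\begin{equation}\label{lrt}
T_n(\Theta)=2\sup_{\mu(\Theta)=1}\sum_{i=1}^n\log p_\mu(Y_i)
-2\sup_{\lambda\in\Theta}\sum_{i=1}^n\log p_\lambda(Y_i).
\end{equation}
For $\Theta$ compact or equal to $(0,\infty)$, the first supremum is attained at a measure $\hat\mu_n$ with finitely many atoms, the nonparametric maximum likelihood estimator; see Jewell (1982) and Lindsay (1995). Throughout, the $Y_i$ are i.i.d.\ with density $p_1$. Other rates reduce to this one by scaling.

Wilks' theorem fails for mixtures, and the question of what replaces it goes back to Hartigan (1985). For several families with a compact parameter set, the limit is known to be the supremum of a Gaussian process over an infinite-dimensional cone (Aza\"\i s, Gassiat and Mercadier 2009), but this does not give its distribution. Less is known for unbounded parameter sets. For Gaussian location mixtures with growing support, Jiang and Zhang (2019) placed the rate of divergence between $\sqrt{\log n}$ and $\log n$. Zhang and Volgushev (2025) review the state of the problem.

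We solve both forms of the problem for exponential mixtures, with explicit constants.

\begin{theorem}\label{free}
Let $\Theta=(0,\infty)$. As $n\to\infty$,
$$
\frac{T_n(\Theta)-\frac1{2\pi}\log n}{\sqrt{\frac{2(\pi-1)}{\pi^2}\log n}}
$$
converges in law to a standard normal variable.
\end{theorem}

To leading order, the centering is Kac's (1943) expected number of roots in $(0,1)$ of a polynomial of degree $n$ with i.i.d.\ Gaussian coefficients. The next theorem explains the coincidence. Let
$$
f(x)=\sum_{k=0}^\infty\xi_kx^k,\qquad -1<x<1,
$$
where the $\xi_k$ are independent standard real Gaussians, and let $\eta$ be an independent uniform element of $\{0,1\}$. For a random integer $V\ge0$, we write $\chi^2_V$ for the sum of the squares of $V$ standard Gaussians that are independent of each other and of $V$.

\begin{theorem}\label{bounded}
Let $\Theta=[\lambda_-,\lambda_+]$ with $\frac12<\lambda_-<1<\lambda_+<\infty$, and let $N$ be the number of zeros of $f$ in $[1-1/\lambda_-,\,1-1/\lambda_+]$. Then $T_n(\Theta)$ converges in law to $\chi^2_{N+\eta}$.
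\end{theorem}

The condition $\lambda_->\frac12$ says that the chi-square divergence of every $p_\lambda$, $\lambda\in\Theta$, from $p_1$ is finite. Since \eqref{lrt} is unchanged by a one-to-one transformation of the data, both theorems also cover Gumbel location mixtures and scale mixtures of Weibull laws of known shape.

\subsection{The cone of alternatives}

The process $X(t)=f(\tanh t)\sech t$ is stationary, with covariance $\sech(s-t)$. For a compact interval $I$, let $N(I)$ be the number of zeros of $X$ in $I$, and let
\begin{equation}\label{Lam}
\Lambda(I)=\sup_\nu\Big\{2\int X\,d\nu-\iint\sech(s-t)\,d\nu(s)\,d\nu(t)\Big\},
\end{equation}
where $\nu$ ranges over finite positive measures on $I$. This is the squared length of the projection of white noise onto a cone of moment sequences. Our central result is an exact identity.

\begin{theorem}\label{identity}
For every compact interval $I$, the variable $\Lambda(I)$ has the same law as $\chi^2_{N(I)+\eta}$.
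\end{theorem}

In other words, the $k$th chi-bar-squared weight, or conic intrinsic volume, of the moment cone is $\frac12\pr(N(I)=k)+\frac12\pr(N(I)=k-1)$. Put
$$
\Sigma(t)=\frac2\pi\arcsin(\sech t),\qquad t\ge0 .
$$

\begin{corollary}\label{moments}
Let $I$ have length $\ell$.
\begin{description}
\item{\bf (i)} We have $\ev\Lambda(I)=\frac\ell\pi+\frac12$ and $\Var\Lambda(I)=\frac{2\ell}\pi+\frac54+\Var N(I)$, where
$$
\Var N(I)=\frac{2\ell}\pi-\frac4{\pi^2}\log\cosh\ell-\frac{1-\Sigma(\ell)^2}4 .
$$
\item{\bf (ii)} As $\ell\to\infty$, the ratio $(\Lambda(I)-\ell/\pi)/\sqrt{4(\pi-1)\ell/\pi^2}$ converges in law to a standard normal variable.
\end{description}
\end{corollary}

\subsection{The number of components}

Let $K_n(\Theta)$ be the number of atoms of $\hat\mu_n$. Polyanskiy and Wu (2020) bounded this number by $O(\log n)$ for light-tailed families, and left exponential mixtures as an open problem.

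\begin{theorem}\label{atoms}
\begin{description}
\item{\bf (i)} In the setting of Theorem \ref{bounded}, $K_n(\Theta)$ converges in law to $1+K$, where $K$ is a random integer with
$$
\ev K=\frac12+\ev N-\frac14\Var N
=\frac12+\frac\ell{2\pi}+\frac{\log\cosh\ell}{\pi^2}+\frac{1-\Sigma(\ell)^2}{16},
$$
and $\ell=\frac12\log\frac{2\lambda_+-1}{2\lambda_--1}$.
\item{\bf (ii)} For $\Theta=(0,\infty)$, there is $c>0$ such that $\pr(K_n(\Theta)\ge c\log n)\to1$.
\end{description}
\end{theorem}

Part (i) suggests that $K_n/\log n\to\frac1{4\pi}+\frac1{2\pi^2}$ in the unrestricted case. We do not prove this, nor any upper bound to match (ii).

\subsection{Angles and Blaschke products}

An intrinsic volume of a polyhedral cone is a sum, over faces, of an internal angle times an external angle. These angles are Gaussian orthant probabilities, and can rarely be evaluated. Our starting point is the key step in the proof by Peres and Vir\'ag (2005) that the zeros of the complex i.i.d.\ series are determinantal: conditioning on zeros amounts to multiplying by a Blaschke product. On the real axis, the only effect of this product on an orthant probability is a known change of signs. Hence, when $I$ is replaced by a finite set, both angles of every face are probabilities of sign patterns of the unconditioned process $X$. The sum over faces then involves two independent copies of $X$. A Pfaffian identity lets us replace them by a single copy, after which the sum counts sign changes.

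\medskip
\noindent{\bf Remarks on the literature.}
Chi-bar-squared laws come from order-restricted inference; see Shapiro (1985), and Lindsay (1995) for their role in mixtures. Goldstein, Nourdin and Peccati (2017) proved general central limit theorems for them, in which the mean and variance must be supplied for each cone. The closest precedent for Theorem \ref{free} is the work of Groeneboom and Pyke (1983) on the larger class of decreasing densities, where the estimator is given explicitly by a concave majorant. Against alternatives with only two exponential components, the statistic grows like $\log\log n$; see Liu, Pasarica and Shao (2003). Gu, Koenker and Volgushev (2018) discuss the use of nonparametric tests of homogeneity in practice.

The real zeros of $f$ form a Pfaffian process (Forrester 2010; Matsumoto and Shirai 2013), so the weights in Theorem \ref{bounded} are determined by an explicit kernel. The leading term of $\Var N(I)$ is the constant of Maslova (1974). The expansion in orthogonal polynomials in Section \ref{s.bounded} follows Aza\"\i s, Gassiat and Mercadier (2009).

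\section{Conditioning and preliminaries}

\noindent{\bf Nondegeneracy.}
The process $X$ is real analytic and has an everywhere positive spectral density. So it is ergodic, and its values and derivatives at distinct points form nondegenerate Gaussian vectors. We use Bulinskaya's lemma in the following form (Aza\"\i s and Wschebor 2009, Chapter 6). A random $C^1$ map from an open subset of $\R^d$ to $\R^{d+1}$, whose values have locally uniformly bounded densities, a.s.\ has no zero. In particular, the zeros of $X$ are a.s.\ simple.

\medskip
\noindent{\bf Conditioning on zeros.}
Part (i) below is the real form of the proposition of Peres and Vir\'ag; the factor $\tanh(a-t)$ is a Blaschke factor in the variable $x=\tanh t$.

\begin{lemma}\label{blaschke}
Let $t_i$, $i\in S$, be finitely many distinct reals, and let $B_S(t)=\prod_{i\in S}\tanh(t_i-t)$.
\begin{description}
\item{\bf (i)} Given $X(t_i)=0$ for $i\in S$, the process $X$ has the law of $B_SX$.
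\item{\bf (ii)} The inverse of $A_S=(\sech(t_i-t_j))_{i,j\in S}$ has entries $\sech(t_i-t_j)/(d_id_j)$, where $d_j=B_{S\setminus\{j\}}(t_j)$.
\end{description}
\end{lemma}

\begin{proof}
For one point $a$, part (i) is the identity
$$
\sech(s-t)-\sech(a-s)\sech(a-t)=\tanh(a-s)\tanh(a-t)\sech(s-t).
$$
Conditioning $B_SX$ to vanish at a new point is the same as conditioning $X$ to vanish there, so (i) follows by induction.

A principal block of $A_S^{-1}$ is the inverse of the conditional covariance of the corresponding variables given the others. By (i), the diagonal entries are therefore $d_j^{-2}$. For $i\ne j$, put $\beta=B_{S\setminus\{i,j\}}$ and $\rho=\sech(t_i-t_j)$. Inverting a $2\times2$ matrix gives the entry $-\rho/[\beta(t_i)\beta(t_j)(1-\rho^2)]$. Since $1-\rho^2=\tanh^2(t_i-t_j)$, this equals $\rho/(d_id_j)$.
\end{proof}

\noindent{\bf Products of signs.}
The next formula is due to Matsumoto and Shirai (2013). We include a short proof based on Lemma \ref{blaschke}.

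\begin{lemma}\label{signs}
Let $t_1<\dots<t_k$ and $\sigma_j=\sgn X(t_j)$. Then $\ev\,\sigma_1\cdots\sigma_k$ is $0$ for odd $k$, and is $\Pf[\Sigma(t_j-t_i)]_{i<j}$ for even $k$.
\end{lemma}

\begin{proof}
The odd case holds by symmetry. Let $k$ be even. By the identity of Plackett (1954), the derivative of $\ev\prod_i\sigma_i$ with respect to the correlation $\rho$ of $X(t_1)$ and $X(t_j)$ is
$$
\frac2{\pi\sqrt{1-\rho^2}}\;\ev\Big(\prod_{i\ne1,j}\sigma_i\,\Big|\,X(t_1)=X(t_j)=0\Big).
$$
By Lemma \ref{blaschke}(i), the conditioning flips exactly the $j-2$ signs with $1<i<j$. By the chain rule, the two sides of
$$
\ev\prod_i\sigma_i=\sum_{j=2}^k(-1)^j\,\Sigma(t_j-t_1)\;\ev\prod_{i\ne1,j}\sigma_i
$$
have the same derivative in $t_1$. Both tend to $0$ as $t_1\to-\infty$, so they are equal. This is the recursion that defines the Pfaffian.
\end{proof}

We also need the Pfaffian of a sum (Stembridge 1990). For antisymmetric matrices $U,V$ indexed by $\{1,\dots,2k\}$,
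\begin{equation}\label{pfsum}
\Pf(U+V)=\sum_{|J|\ \rm even}(-1)^{\sum_{i\in J}i-|J|/2}\,\Pf(U_J)\Pf(V_{J^c}).
\end{equation}

\section{A Pfaffian formula for the support}

This section proves Theorem \ref{identity} and Corollary \ref{moments}. We first restrict $\nu$ in \eqref{Lam} to a finite set $t_1<\dots<t_p$. Write $X_j=X(t_j)$, $\sigma_j=\sgn X_j$ and $A=(\sech(t_i-t_j))_{i,j}$. The problem is then to maximize $2w\cdot X-w^TAw$ over $w\in[0,\infty)^p$. Let $\hat S$ be the support of the unique maximizer. For $J\subset\{1,\dots,p\}$, put
$$
e_i(J)=(-1)^{\#\{j\in J\,:\,j>i\}}.
$$

\begin{proposition}\label{support}
\begin{description}
\item{\bf (i)} Given $\hat S$, the maximum has law $\chi^2_{|\hat S|}$.
\item{\bf (ii)} For all $z_1,\dots,z_p$,
\begin{equation}\label{gen}
\ev\prod_{j\in\hat S}z_j=2^{-p}\sum_{|J|\ \rm even}\ \prod_{i\notin J}\big(1+e_i(J)z_i\big)\,
\Pf\big[(1-z_iz_j)\Sigma(t_j-t_i)\big]_{i<j\in J}.
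\end{equation}
\item{\bf (iii)} $|\hat S|$ has the same law as $\eta$ plus the number of sign changes in $\sigma_1,\dots,\sigma_p$.
\end{description}
\end{proposition}

\begin{proof}
{\bf (i)} By the first-order conditions, $\hat S=S$ if and only if
\begin{equation}\label{kkt}
A_S^{-1}X_S>0\qquad\text{and}\qquad X_j-A_{jS}A_S^{-1}X_S\le0\quad\text{for all }j\notin S.
\end{equation}
In that case the maximum is the squared length of the standard Gaussian vector $A_S^{-1/2}X_S$. The first condition depends only on the direction of this vector, and the second is independent of the vector. This proves (i).

\smallskip
{\bf (ii)} By Lemma \ref{blaschke}(i), the variables in the second condition of \eqref{kkt} have the law of $(B_S(t_j)X_j)_{j\notin S}$. The vector in the first condition has covariance $A_S^{-1}$, so by Lemma \ref{blaschke}(ii) it has the law of $(X_j/d_j)_{j\in S}$. The sign of $B_S(t_j)$ for $j\notin S$, and of $d_j$ for $j\in S$, is
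$$
\eps_j(S)=(-1)^{\#\{i\in S\,:\,i<j\}}.
$$
Let $\tau$ be an independent copy of $\sigma$. We conclude that $\ev\prod_{j\in\hat S}z_j=\ev\,\Gamma(\sigma,\tau)$, where
$$
\Gamma(\sigma,\tau)=\sum_S\ \prod_{j\in S}z_j\frac{1+\eps_j(S)\sigma_j}2\ \prod_{j\notin S}\frac{1-\eps_j(S)\tau_j}2 .
$$
Expand the products, and let $J$ be the set of indices at which the second summand is chosen. Since $\prod_{j\in J}\eps_j(S)=\prod_{i\in S}e_i(J)$, the sum over $S$ factorizes:
\begin{equation}\label{factor}
\Gamma(\sigma,\tau)=2^{-p}\sum_J\ \prod_{i\notin J}\big(1+e_i(J)z_i\big)\prod_{i\in J}\big(e_i(J)z_i\sigma_i-\tau_i\big).
\end{equation}
Terms with $|J|$ odd have mean zero. If $|J|$ is even, then $e_i(J)=(-1)^k$ when $i$ is the $k$th element of $J$. By Lemma \ref{signs}, the mean of the last product in \eqref{factor} is then the expansion \eqref{pfsum}, with $U_{ij}=-z_iz_j\Sigma(t_j-t_i)$ and $V_{ij}=\Sigma(t_j-t_i)$ for $i<j$ in $J$. This gives \eqref{gen}.

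\smallskip
{\bf (iii)} Let all the $z_j$ equal $z$. The Pfaffian in \eqref{gen} becomes $(1-z^2)^{|J|/2}\,\ev\prod_{i\in J}\sigma_i$. This is also the mean of $\prod_{i\in J}(e_i(J)z\sigma_i-\sigma_i)$. Using \eqref{factor} with $\tau=\sigma$, we get
$$
\ev z^{|\hat S|}=\ev\,\Gamma(\sigma,\sigma).
$$
A set $S$ contributes to $\Gamma(\sigma,\sigma)$ exactly when, for every $j$, we have $j\in S$ if and only if $\sigma_j=\eps_j(S)$. This forces $\eps_{j+1}(S)=-\sigma_j$, whether or not $j\in S$. Since $\eps_1(S)=1$, just one set contributes. It contains $1$ when $\sigma_1=1$, and contains $j+1$ when $\sigma_{j+1}\ne\sigma_j$. Finally, $\sigma_1$ is uniform and independent of the sign changes, by the symmetry $X\mapsto-X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{identity}]
Apply Proposition \ref{support} to the grid that divides $I$ into $2^k$ equal parts, and let $k\to\infty$. By continuity, the maxima increase to $\Lambda(I)$. The zeros of $X$ are a.s.\ simple and avoid the endpoints, so the numbers of sign changes increase to $N(I)$.
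\end{proof}

\begin{proof}[Proof of Corollary \ref{moments}]
{\bf (i)} Use the same grids, with mesh $h$. Put
$$
s_d=\Sigma(dh),\qquad q_d=s_{d+1}s_{d-1}-s_d^2 .
$$
The function $\Sigma$ is smooth on $[0,\infty)$, with $\Sigma(0)=1$ and $\Sigma'=-\frac2\pi\sech$. The indicator $(1-\sigma_j\sigma_{j+1})/2$ of a sign change has mean $(1-s_1)/2=h/\pi+O(h^2)$. By Lemma \ref{signs}, two such indicators at distance $d\ge1$ have covariance $q_d/4$. Also $q_d=h^2\psi(dh)+O(h^3)$, where
$$
\psi=\Sigma\Sigma''-\Sigma'^2=(\Sigma\Sigma')'-2\Sigma'^2 .
$$
By monotone convergence,
\begin{equation}\label{varN}
\ev N(I)=\frac\ell\pi,\qquad \Var N(I)=\frac\ell\pi+\frac\Psi2,\qquad\text{where }\Psi=\int_0^\ell(\ell-t)\psi(t)\,dt .
\end{equation}
Integration gives $\Psi=\frac12(\Sigma(\ell)^2-1)+\frac{2\ell}\pi-\frac8{\pi^2}\log\cosh\ell$. Now use Theorem \ref{identity}, together with $\ev\chi^2_V=\ev V$ and $\Var\chi^2_V=2\ev V+\Var V$.

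\smallskip
{\bf (ii)} Cuzick (1976) proved that the number of zeros of a centered stationary Gaussian process is asymptotically normal, provided that the covariance is smooth, it and its second derivative are in $L^2$, and the variance of the count grows linearly. By (i) this applies to $V=N(I)+\eta$, with $\Var V\sim(\frac2\pi-\frac4{\pi^2})\ell$. Given $V$, the variable $(\chi^2_V-V)/\sqrt{2V}$ is asymptotically standard normal, and $V/\ell\to1/\pi$ in probability. So $V$ and $\chi^2_V-V$ are asymptotically independent normal variables, and their variances add.
\end{proof}

\section{The number of atoms in the Gaussian problem}

The functional in \eqref{Lam} is weakly continuous and tends to $-\infty$ as the mass of $\nu$ grows. It is strictly concave, because $\sech$ has a positive Fourier transform. So it has a unique maximizer $\hat\nu$. The first-order conditions say that the {\bf residual}
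$$
R(t)=X(t)-\int\sech(t-s)\,d\hat\nu(s)
$$
is nonpositive on $I$ and vanishes on the support of $\hat\nu$.

\begin{lemma}\label{generic}
Fix an interior point $t_*$ of $I$. Almost surely, $R$ has finitely many zeros in $I$, and these are exactly the atoms of $\hat\nu$. Moreover, $R''<0$ at interior zeros, $R'\ne0$ at any zero that is an endpoint, and $R(t_*)\ne0$.
\end{lemma}

\begin{proof}
The function $R$ is analytic on $\R$. It is a.s.\ not identically zero, since $X$ does not tend to $0$ at infinity. So it has finitely many zeros in $I$, say $k$ in the interior and $j$ at endpoints. The $k$ interior locations and the $k+j$ masses, which may be zero, solve $2k+j$ equations: $R=R'=0$ at the interior zeros and $R=0$ at the others. If one of the assertions fails, then either one unknown is fixed (a mass is $0$, or a location is $t_*$), or one more equation holds ($R''=0$ at an interior zero, or $R'=0$ at an endpoint zero). In each of these countably many cases we have a zero of a smooth nondegenerate Gaussian map from an open subset of $\R^d$ to $\R^{d+1}$. Bulinskaya's lemma excludes this.
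\end{proof}

\begin{proposition}\label{meanK}
The number $K(I)$ of atoms of $\hat\nu$ satisfies
$$
\ev K(I)=\tfrac12+\ev N(I)-\tfrac14\Var N(I).
$$
\end{proposition}

\begin{proof}
Use the grids of the previous section, and let $K_h$ be the number of maximal runs of consecutive indices in $\hat S$. By compactness and uniqueness, the grid maximizers converge weakly to $\hat\nu$. So their residuals $R_h$ converge to $R$ in $C^2(I)$. For small $h$, the support of the grid maximizer therefore lies in small neighborhoods of the atoms of $\hat\nu$, and meets each of them.

Near an interior atom, $R_h$ is strictly concave and is nonpositive on the grid, so it vanishes at no more than two grid points, which must be adjacent. Near an endpoint atom, $R_h$ is strictly monotone. Hence $K_h=K(I)$ for small $h$. Since $K_h\le|\hat S|$, which is bounded in $L^2$ by Proposition \ref{support}(iii) and \eqref{varN}, we get $\ev K_h\to\ev K(I)$.

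Let $\phi_j=-1$ if $j\in\hat S$, and $\phi_j=1$ otherwise. Then
\begin{equation}\label{runs}
4K_h=(1-\phi_1)+(1-\phi_p)+\sum_{j=1}^{p-1}(1-\phi_j\phi_{j+1}).
\end{equation}
To compute $\ev\prod_{j\in F}\phi_j$, take $z_j=-1$ on $F$ and $z_j=1$ off $F$ in \eqref{gen}. The matrix entry for $i<j$ is $2s_{j-i}$ if exactly one of $i,j$ lies in $F$, and is $0$ otherwise. So $J$ contributes only if $|J\cap F|=|J\setminus F|$ and $e_i(J)=z_i$ for all $i\notin J$. Its contribution is then $2^{-|J|}$ times the Pfaffian.

For $F=\{1\}$, only $J=\{1,2\}$ contributes, so $\ev\phi_1=s_1/2$. The same holds for $\phi_p$. For $F=\{j,j+1\}$, the contributing sets are those among the following that lie in $\{1,\dots,p\}$:
\begin{itemize}
\item $\{j-1,j+1\}$ and $\{j,j+2\}$, each giving $s_2/2$;
\item $\{j-1,j,j+1,j+2\}$, giving $(s_1^2-s_2^2)/4$;
\item $F\cup\{i,i+1\}$ with $|i-j|\ge2$, giving $q_{|i-j|}/4$.
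\end{itemize}
Thus $\ev\phi_j\phi_{j+1}\to\frac12$ for $j=1$ and $j=p-1$. For the other $j$,
$$
1-\ev\phi_j\phi_{j+1}=\frac{3h}\pi-\frac14\sum_{i:\,|i-j|\ge2}q_{|i-j|}+O(h^2).
$$
Substituting in \eqref{runs} gives $4\ev K(I)=2+3\ell/\pi-\Psi/2$. Now compare with \eqref{varN}.
\end{proof}

\section{Bounded sets of rates}\label{s.bounded}

Here we prove Theorem \ref{bounded} and Theorem \ref{atoms}(i). Let $P$ be the law with density $p_1$, and let $\varphi_0=1,\ \varphi_1=1-y,\dots$ be the Laguerre polynomials, which are orthonormal in $L^2(P)$. Their generating function shows why the i.i.d.\ series appears:
$$
\frac{p_\lambda(y)}{p_1(y)}=\sum_{k=0}^\infty x^k\varphi_k(y),\qquad x=1-\frac1\lambda .
$$
Denote the series by $r_x(y)$. In this section we regard $\mu$ as a measure in the variable $x$, on an interval $[x_-,x_+]\subset(-1,1)$ that has $0$ in its interior. Let $I=\tanh^{-1}[x_-,x_+]$. Its length is the number $\ell$ in Theorem \ref{atoms}.

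\begin{proof}[Proof of Theorem \ref{bounded}]
Fix $\theta$ with $\max|x_\pm|<\theta<1$. Put $\mathcal E=\sum_{k\ge0}\theta^{k-2}|\varphi_k|\in L^2(P)$ and $\xi_{n,k}=n^{-1/2}\sum_i\varphi_k(Y_i)$. By the central limit theorem and the bound $\ev|\xi_{n,k}|\le1$, the sequence $(\xi_{n,k})_{k\ge1}$ converges in law to $(\xi_k)_{k\ge1}$ in the norm $\sum_k\theta^k|\cdot|$. Square integrability and the law of large numbers give, in probability,
$$
n^{-1/2}\max_i\mathcal E(Y_i)\to0,\qquad
\sum_{j,k\ge0}\theta^{j+k}\Big|\frac1n\sum_i\varphi_j(Y_i)\varphi_k(Y_i)-\one_{j=k}\Big|\to0 .
$$
By Skorokhod's theorem, we may couple the samples so that all three limits hold a.s.

The sets $\mathcal C_n=\{\sqrt n\,(\int x^kd\mu)_{k\ge1}\}$, with $\mu$ a probability measure on $[x_-,x_+]$, are convex, contain $0$, and increase with $n$. The closure in $\ell^2$ of their union is
$$
\mathcal C=\R\times\Big\{\Big(\int x^{k-2}\,d\nu\Big)_{k\ge2}:\ \nu\text{ a finite positive measure on }[x_-,x_+]\Big\}.
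$$
For one inclusion, take $\nu=\sqrt n\,x^2\mu$. For the other, the closure is a convex cone that contains every $(x^k)_{k\ge1}$. Dividing by $|x|$ and letting $x\to0$ from either side shows that it contains the whole first axis, and hence all of $\mathcal C$.

Every $v\in\mathcal C$ satisfies $|v_k|\le\theta^{k-2}\|v\|$. So $g_v=n^{-1/2}\sum_kv_k\varphi_k$ satisfies $|g_v|\le n^{-1/2}\|v\|\,\mathcal E$. A Taylor expansion gives, uniformly on bounded subsets of $\mathcal C$,
$$
2\sum_i\log(1+g_v(Y_i))\longrightarrow q(v):=2\sum_{k\ge1}v_k\xi_k-\|v\|^2 .
$$
Let $v_n\in\mathcal C_n$ correspond to $\hat\mu_n$, so that it maximizes the left side over $\mathcal C_n$. The left side is concave and vanishes at $0$, while $q\le-1$ on a large sphere in $\mathcal C$. Hence $v_n$ is bounded, and $q(v_n)\to\max_{\mathcal C}q$.

The maximum splits into $\xi_1^2$ and
$$
\max_\nu\Big\{2\int f\,d\nu-\iint\frac{d\nu(x)\,d\nu(x')}{1-xx'}\Big\},
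$$
where now $f=\sum_{k\ge0}\xi_{k+2}x^k$. Substituting $x=\tanh t$ and multiplying the masses by $\cosh t$ turns this into $\Lambda(I)$. The statistic for the best single exponential against $p_1$ is, for large $n$, $2n(\bar Y-1-\log\bar Y)$, which tends to $\xi_1^2$. Thus $T_n(\Theta)\to\Lambda(I)$, and Theorem \ref{identity} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{atoms}(i)]
Keep the same coupling, and let $v^*$ maximize $q$, with associated measure $\nu^*$. We have $q(v^*)-q(v)\ge\|v-v^*\|^2$ on $\mathcal C$, so $v_n\to v^*$. Convergence of moments gives $\sqrt n\,x^2\hat\mu_n\to\nu^*$ and $\hat\mu_n\to\delta_0$ weakly. So for large $n$ there is an atom of $\hat\mu_n$ near $0$, and near each atom of $\nu^*$.

By optimality of $\hat\mu_n$, the function
$$
\Delta_n(x)=n^{-1/2}\sum_i\Big(\frac{r_x(Y_i)}{1+g_{v_n}(Y_i)}-1\Big)
$$
is nonpositive on $[x_-,x_+]$ and vanishes at the atoms. Interior atoms are therefore multiple zeros. Expand $(1+g)^{-1}=1-g+O(g^2)$, and use $|r_x|\le\mathcal E$ and $v_1^*=\xi_1$. Uniformly for complex $|x|\le\theta$, we get
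$$
\Delta_n(x)\longrightarrow\sum_{k\ge2}x^k(\xi_k-v_k^*).
$$
At $x=\tanh t$, the limit equals $x^2R(t)\cosh t$. Apply Lemma \ref{generic} with $t_*=0$. The zeros of the limit in $[x_-,x_+]$ are $0$ and the atoms of $\nu^*$. They are double in the interior and simple at the endpoints. By Hurwitz's theorem, for large $n$ there is at most one atom of $\hat\mu_n$ near each of them, and there are no other atoms. So $K_n(\Theta)\to1+K(I)$. Proposition \ref{meanK} and Corollary \ref{moments}(i) give the mean.
\end{proof}

\section{The unrestricted test}

It remains to prove Theorem \ref{free} and Theorem \ref{atoms}(ii). Let $\Theta=(0,\infty)$, and put
$$
T_n^0=2\sum_i\log\frac{p_{\hat\mu_n}(Y_i)}{p_1(Y_i)} .
$$
Then $T_n^0-T_n(\Theta)$ is tight. Write $L=\log n$ and $\omega=\log L$. The letter $C$ denotes absolute constants, and $n$ is large.

\begin{proposition}\label{sandwich}
There is a coupling under which, with probability tending to $1$,
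$$
\Lambda'-1\le T_n^0\le\Lambda''+C\omega^3 .
$$
Here each of $\Lambda',\Lambda''$ has the law of $\Lambda(I)$ for a deterministic interval $I$ of length $L/2+O(\omega)$.
\end{proposition}

Since $\omega^3=o(\sqrt L)$, Theorem \ref{free} follows at once from this proposition and Corollary \ref{moments}(ii). The proof of the proposition uses two lemmas. In the first, $Z$ denotes the increments of a right-continuous function, and integrals against $Z$ are defined by parts.

\begin{lemma}\label{monotone}
Let $\rho$ be an atomless measure of mass at most $M$ on an interval $E$. Suppose that $|Z(J)|\le\sqrt{H(\rho(J)+\delta)}$ for all intervals $J\subset E$. If $h$ is bounded and continuous, with at most four monotone pieces, then
$$
\Big|\int_Eh\,dZ\Big|\le C\sqrt{H\delta}\,\sup|h|+C\sqrt{H\log(1+M/\delta)}\;\|h\|_{L^2(\rho)} .
$$
\end{lemma}

\begin{proof}
Split $E$ into at most eight intervals on which $h$ has constant sign and $|h|$ is monotone. Parametrize one of them by its $\rho$-measure $s$, starting from the end where $|h|$ is largest. Each set $\{|h|>c\}$ is an initial interval, of measure $s_c$ say, and
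$$
|Z(\{|h|>c\})|\le\sqrt{H\delta}+\sqrt H\int_0^{s_c}\frac{ds}{2\sqrt{s+\delta}} .
$$
Integrate over $0<c<\sup|h|$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\noindent{\bf The good event.}
From now on $Z=\sum_i\delta_{Y_i}-nP$, and $\|\cdot\|$ is the norm of $L^2(nP)$. Let $M=L^{20}$. Split $(0,\infty)$ into
$$
E_-=(0,y_0],\qquad E_0=(y_0,y_1),\qquad E_+=[y_1,\infty),
$$
with $nP(E_\pm)=M$. On a suitable probability space there is a Brownian motion $W$ such that, with $\zeta=\int_0^\infty e^{-y/2}dW$, the following hold with probability tending to $1$.
\begin{description}
\item{(a)} $|Z(J)|\le\sqrt{H(nP(J)+H)}$, with $H=CL$ for all intervals $J$, and with $H=C\omega$ for all intervals $J\subset E_\pm$.
\item{(b)} Both $(0,\min Y_i]$ and $[\max Y_i,\infty)$ have $nP$-measure at least $1/\omega$.
\item{(c)} $\big|Z((0,y])-\sqrt n\big(\int_0^ye^{-s/2}dW-\zeta P((0,y])\big)\big|\le CL$ for all $y$.
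\item{(d)} $|\zeta|\le\omega$; $|W(y)|\le y$ for $y\ge y_1$; and $|W(J)|\le\sqrt{C\omega(|J|+L^{-20})}$ for all intervals $J\subset[0,L]$.
\end{description}
Part (c) is the theorem of Koml\'os, Major and Tusn\'ady (1975): the uniform empirical process can be coupled to within $O(n^{-1/2}\log n)$ of a Brownian bridge. For (a), apply Bernstein's inequality to the intervals whose endpoints cut off integer $nP$-mass, take a union bound, and interpolate by monotonicity. The last part of (d) follows likewise from a grid of mesh $L^{-20}$ and the reflection principle. The other parts are immediate. We work on this event, and write
$$
Q_E(m)=2\int_Em\,dW-\int_Em^2\,dy .
$$

\begin{lemma}\label{expand}
Let $g$ be smooth on an interval $E$, with at most two monotone pieces. Suppose that
$$
\sup_E|g|\le CL^{-8},\qquad\|g\one_E\|\le CL^2,\qquad\sqrt n\,\Big|\int_Eg\,dP\Big|\le L^{-1}.
$$
Then, with $m(y)=\sqrt n\,e^{-y/2}g(y)$, we have, uniformly in $g$,
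$$
2\sum_{Y_i\in E}\log(1+g(Y_i))-2n\int_Eg\,dP=Q_E(m)+o(1).
$$
\end{lemma}

\begin{proof}
The left side equals
$$
2\int_Eg\,dZ-\big(1+O(L^{-8})\big)\Big(\|g\one_E\|^2+\int_Eg^2\,dZ\Big),
$$
and $\|g\one_E\|^2=\int_Em^2\,dy\le CL^4$. By (a) and Lemma \ref{monotone}, $|\int_Eg^2\,dZ|\le CL^{-5}$. The total variation of $g\one_E$ is $O(L^{-8})$, so (c) gives
$$
\int_Eg\,dZ=\int_Em\,dW-\zeta\sqrt n\int_Eg\,dP+O(L^{-7}).
$$
The middle term is $O(\omega/L)$.
\end{proof}

\noindent{\bf Exponentials and the process $X$.}
For fixed $b\ge0$ and $u=e^{2t}$, the functions $\sqrt{2u}\,e^{-u(y-b)}$ have inner products $\sech(t-t')$ in $L^2[b,\infty)$. Their integrals against $W$ thus form a copy of $X$. Consequently, the supremum of $Q_{[b,\infty)}$ over positive combinations of the functions $e^{-uy}$ with $u_1\le u\le u_2$ is a copy of $\Lambda([\frac12\log u_1,\frac12\log u_2])$.

Put $a=L^{10}$. Let $\Lambda'$ be this supremum for $b=0$ and $u\in[a,n/M]$. Let $\Lambda''$ be the one for $b=y_0$ and $u\in[a,n\omega]$. Both have laws as required in Proposition \ref{sandwich}.

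\begin{proof}[Proof of Proposition \ref{sandwich}]
{\bf Step 1: the lower bound.}
Let $m=\sum_jc_je^{-u_jy}$ attain $\Lambda'$; the sum is finite by Lemma \ref{generic}. Optimality under scaling gives $\int m^2=\Lambda'$. By Corollary \ref{moments}, we may assume that $\Lambda'\le L$. Since
$$
\int m^2=\sum_{i,j}\frac{c_ic_j}{u_i+u_j}\ge\frac{M\,m(0)^2}{2n},
$$
the decreasing function $g_0=n^{-1/2}e^{y/2}m$ is at most $L^{-8}$. Also $m(y)\le\sqrt{L/y}$ by monotonicity, and $m(y)\le e^{1-ay}m(1/a)$ for $y\ge1/a$. Hence $\kappa=\int me^{-y/2}dy\le C\sqrt{L/a}$.

Let $g=g_0-\kappa/\sqrt n$. Then $\int g\,dP=0$, and $(1+g)p_1$ is a mixture with rates $1$ and $u_j+\frac12$. By Lemma \ref{expand},
$$
T_n^0\ge Q_{(0,\infty)}(m-\kappa e^{-y/2})+o(1)=\Lambda'-2\kappa\zeta+\kappa^2+o(1)=\Lambda'+o(1).
$$

\noindent{\bf Step 2: a first bound on the estimator.}
The function $r=p_{\hat\mu_n}/p_1$ is convex. Put $g=r-1$ and $h=\sqrt r-1$. For every $y$, we have $h\ge h(y)$ on at least one of the two tails $(0,y]$ and $[y,\infty)$. For an interval $E$, let
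$$
\mathcal L_E=\sum_{Y_i\in E}\log r(Y_i)-n\int_Eg\,dP ,
$$
so that $T_n^0/2=\mathcal L_{(0,\infty)}=\mathcal L_{E_-}+\mathcal L_{E_0}+\mathcal L_{E_+}$. Let $\beta_E$ be the maximum of $1$ and the values $h(Y_i)$ with $Y_i\in E$. Since $\log r\le2h$ and $g=2h+h^2$,
\begin{equation}\label{hell}
\mathcal L_E\le2\int_E\min(h,\beta_E)\,dZ-\|h\one_E\|^2 .
\end{equation}
Take $E=(0,\infty)$. If $\beta_E>1$, then $h\ge\beta_E$ on a tail that contains a sample point. So (b) gives $\beta_E\le1+\sqrt\omega\,\|h\|$. By \eqref{hell}, (a) and Lemma \ref{monotone},
$$
0\le T_n^0/2\le CL+CL\sqrt\omega\,\|h\|-\|h\|^2 .
$$
Therefore $\|h\|\le L^2$. Both tails of any point of $[y_0/2,y_1+1]$ have $nP$-measure at least $M/3$. It follows that $h\le1$, and so $|g|\le3|h|$, on that interval.

\smallskip
\noindent{\bf Step 3: the two ends.}
Let $E=E_\pm$. If $\beta_E>1$, then a tail on which $h\ge\beta_E$ cannot meet $E_0$, so it lies in $E$. Hence $\beta_E\le1+\sqrt\omega\,\|h\one_E\|$. Using \eqref{hell} and Lemma \ref{monotone} with $H=\delta=C\omega$, we get
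$$
\mathcal L_E\le C\omega+C\omega^{3/2}\|h\one_E\|-\|h\one_E\|^2\le C\omega^3 .
$$

\noindent{\bf Step 4: the middle.}
Convexity gives $2g(y+s)-g(y+2s)\le g(y)\le\frac12(g(y-s)+g(y+s))$. Averaging over $s$ shows that $|g(y)|\le C\epsilon^{-1}\int_{y-\epsilon}^{y+\epsilon}|g|$. Take $\epsilon=\frac12\min(y,1)$ and use Step 2 with the Cauchy--Schwarz inequality. For $m=\sqrt n\,e^{-y/2}g$, this yields
\begin{equation}\label{sup}
|m(y)|\le\frac{CL^2}{\sqrt{\min(y,1)}},\qquad y\in E_0 .
\end{equation}
Since $ny_0\ge M$ and $ne^{-y_1}=M$, it follows that $|g|\le CL^{-8}$ on $E_0$. Moreover $\int g\,dP=0$, so
$$
n\Big|\int_{E_0}g\,dP\Big|\le n\int_{E_-\cup E_+}(2|h|+h^2)\,dP\le CL^{12}.
$$
Thus Lemma \ref{expand} applies, and together with Step 3 it gives
\begin{equation}\label{mid}
T_n^0\le Q_{E_0}(m)+C\omega^3 .
\end{equation}

\noindent{\bf Step 5: separating the large rates.}
Let $\lambda_j$ be the atoms of $\hat\mu_n$, and put $u_j=\lambda_j-\frac12$. Then
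$$
m(y)=\sum_jc_je^{-u_jy}-\sqrt n\,e^{-y/2},\qquad c_j>0 .
$$
Lowering a rate that exceeds $1/\min Y_i$ increases the likelihood, so $u_j\le n\omega$ by (b). Let $m_+$ be the sum of the terms with $\lambda_j>2$, and let $m_0=m-m_+$. We claim that
\begin{equation}\label{m0}
|m_0|\le CL^2\quad\text{on }E_0 .
\end{equation}
Write $\gamma,\gamma_0,\gamma_+$ for $m,m_0,m_+$ multiplied by $e^{y/2}$. The function $\gamma$ is convex and is $O(L^2)$ on $[\frac14,2]$, so $\gamma'=O(L^2)$ on $[\frac12,\frac32]$. As $\gamma''$ is also convex, $\gamma''(1)\le\gamma'(\frac32)-\gamma'(\frac12)\le CL^2$. Every term of $\gamma''$ is nonnegative, and comparing term by term gives
$$
\gamma_+(1)\le|\gamma_+'(1)|\le\gamma''(1),\qquad 0\le\gamma_0''(y)\le e\,\gamma''(1)\quad\text{for }0\le y\le1 .
$$
So $\gamma_0(1)$ and $\gamma_0'(1)$ are $O(L^2)$, and Taylor's formula proves \eqref{m0} for $y\le1$. For $y\ge1$, use \eqref{sup} and $m_+(y)\le m_+(1)$.

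By \eqref{m0}, the bound \eqref{sup} holds for $m_+$ as well. Let $m_2$ be the sum of the terms with $u_j>a$, and let $m_1=m-m_2$. We have $0\le m_+-m_2\le e\,m_+(1/a)\le CL^7$. Also $m_2(y)\le CL^7e^{-ay}$ for $y\ge1/a$. Therefore
\begin{equation}\label{m12}
-CL^2\le m_1\le CL^7\ \text{ on }E_0,\qquad\int_{y_0}^\infty m_2\,dy\le CL^{-3}.
\end{equation}
In particular $-\int_{E_0}m_1m_2\le C/L$, so
$$
Q_{E_0}(m)\le Q_{E_0}(m_1)+Q_{E_0}(m_2)+o(1).
$$

The coefficients of the exponential sum $m_1'$, ordered by exponent, change sign at most three times: once at $u=0$, and twice around $u=\frac12$. By Descartes' rule for exponential sums, $m_1$ has at most four monotone pieces. Apply Lemma \ref{monotone} to $W$ and Lebesgue measure, using (d) and \eqref{m12}. With $x$ the norm of $m_1$ in $L^2(E_0,dy)$, we get
$$
Q_{E_0}(m_1)\le o(1)+C\omega x-x^2\le C\omega^2 .
$$
Finally, $Q_{E_+}(m_2)=o(1)$, by the exponential decay of $m_2$, integration by parts and (d). So \eqref{mid} gives
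\begin{equation}\label{final}
T_n^0\le Q_{[y_0,\infty)}(m_2)+C\omega^3\le\Lambda''+C\omega^3 .\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{atoms}(ii)]
Since $1/(2\pi)>1/7$, Theorem \ref{free} and \eqref{final} show that $Q_{[y_0,\infty)}(m_2)\ge L/7$ with probability tending to $1$. Cover the range of $t=\frac12\log u$ used in $\Lambda''$ by at most $L$ consecutive unit intervals. Let $\Lambda_j$ be the supremum of $Q_{[y_0,\infty)}$ corresponding to the $j$th one. Group the terms of $m_2$ according to these intervals. At most $K_n(\Theta)$ groups are nonempty, and the groups have nonnegative inner products. So
$$
Q_{[y_0,\infty)}(m_2)\le\sum_{j\ \rm nonempty}\Lambda_j\le\Big(K_n(\Theta)\sum_j\Lambda_j^2\Big)^{1/2}.
$$
The $\Lambda_j$ form a stationary ergodic sequence whose law does not depend on $n$, and $\ev\Lambda_j^2<\infty$ by Corollary \ref{moments}. Hence $\sum_j\Lambda_j^2\le CL$ with probability tending to $1$, and the claim follows.
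\end{proof}

\begin{thebibliography}{99}\small
\bibitem{agm} J.-M. Aza\"\i s, \'E. Gassiat and C. Mercadier (2009). The likelihood ratio test for general mixture models with or without structural parameter. {\it ESAIM Probab. Stat.} 13.
\bibitem{aw} J.-M. Aza\"\i s and M. Wschebor (2009). {\it Level Sets and Extrema of Random Processes and Fields.} Wiley.
\bibitem{cuz} J. Cuzick (1976). A central limit theorem for the number of zeros of a stationary Gaussian process. {\it Ann. Probab.} 4.
\bibitem{for} P. J. Forrester (2010). The limiting Kac random polynomial and truncated random orthogonal matrices. {\it J. Stat. Mech.}, P12018.
\bibitem{gnp} L. Goldstein, I. Nourdin and G. Peccati (2017). Gaussian phase transitions and conic intrinsic volumes: Steining the Steiner formula. {\it Ann. Appl. Probab.} 27.
\bibitem{gp} P. Groeneboom and R. Pyke (1983). Asymptotic normality of statistics based on the convex minorants of empirical distribution functions. {\it Ann. Probab.} 11.
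\bibitem{gkv} J. Gu, R. Koenker and S. Volgushev (2018). Testing for homogeneity in mixture models. {\it Econometric Theory} 34.
\bibitem{har} J. A. Hartigan (1985). A failure of likelihood asymptotics for normal mixtures. {\it Proc. Berkeley Conference in Honor of J. Neyman and J. Kiefer}, Vol.\ II.
\bibitem{jew} N. P. Jewell (1982). Mixtures of exponential distributions. {\it Ann. Statist.} 10.
\bibitem{jz} W. Jiang and C.-H. Zhang (2019). Rate of divergence of the nonparametric likelihood ratio test for Gaussian mixtures. {\it Bernoulli} 25.
\bibitem{kac} M. Kac (1943). On the average number of real roots of a random algebraic equation. {\it Bull. Amer. Math. Soc.} 49.
\bibitem{kmt} J. Koml\'os, P. Major and G. Tusn\'ady (1975). An approximation of partial sums of independent RV's, and the sample DF. I. {\it Z. Wahrsch. Verw. Gebiete} 32.
\bibitem{lin} B. G. Lindsay (1995). {\it Mixture Models: Theory, Geometry and Applications.} IMS.
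\bibitem{lps} X. Liu, C. Pasarica and Y. Shao (2003). Testing homogeneity in gamma mixture models. {\it Scand. J. Statist.} 30.
\bibitem{mas} N. B. Maslova (1974). On the variance of the number of real roots of random polynomials. {\it Theory Probab. Appl.} 19.
\bibitem{ms} S. Matsumoto and T. Shirai (2013). Correlation functions for zeros of a Gaussian power series and Pfaffians. {\it Electron. J. Probab.} 18.
\bibitem{pv} Y. Peres and B. Vir\'ag (2005). Zeros of the i.i.d.\ Gaussian power series: a conformally invariant determinantal process. {\it Acta Math.} 194.
\bibitem{pla} R. L. Plackett (1954). A reduction formula for normal multivariate integrals. {\it Biometrika} 41.
\bibitem{pw} Y. Polyanskiy and Y. Wu (2020). Self-regularizing property of nonparametric maximum likelihood estimator in mixture models. arXiv:2008.08244.
\bibitem{sha} A. Shapiro (1985). Asymptotic distribution of test statistics in the analysis of moment structures under inequality constraints. {\it Biometrika} 72.
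\bibitem{ste} J. R. Stembridge (1990). Nonintersecting paths, Pfaffians, and plane partitions. {\it Adv. Math.} 83.
\bibitem{zv} Y. Zhang and S. Volgushev (2025). On a surprising behavior of the likelihood ratio test in non-parametric mixture models. arXiv:2509.05610.
\end{thebibliography}

\end{document}
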